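\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\Crit{\operatorname{Crit}}
\def\Rat{\operatorname{Rat}}
\def\B{{\mathbb B}}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\Ar{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\MM{{\mathcal M}}
\def\XX{{\mathcal X}}
\def\de{\delta}
\def\vep{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\Om{\Omega}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{MainCor}[Main]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolic maps near topological Collet--Eckmann maps]
{The proportion of hyperbolic maps near Misiurewicz and topological
Collet--Eckmann maps}
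\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a topological Collet--Eckmann rational map with non-empty Fatou
set. We prove that, apart from a proportion $O(r^{\alpha})$, the maps within
distance $r$ of $f$ are hyperbolic and have no new attracting cycle. For
Misiurewicz maps we find the exact order of this proportion, and for slowly
recurrent Collet--Eckmann maps the exact exponent.
\end{abstract}

\maketitle

\section{Introduction}

Rivera-Letelier \cite{RL} proved that the connectedness locus of the family
$z^d+c$ has Lebesgue density zero at Misiurewicz parameters. Aspenberg
\cite{A1} then showed that hyperbolic maps have density one at each rational
Misiurewicz map with non-empty Fatou set. Some recurrence has since been
allowed. Graczyk and \'Swi\c{a}tek \cite{GS2} treated unicritical parameters
which are typical for harmonic measure. Aspenberg, Bylund and Cui treated
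slowly recurrent Collet--Eckmann rational maps, in families where the
critical multiplicities are fixed \cite{ABC1}. In \cite{ABC2} they treated all
unicritical Collet--Eckmann polynomials, and indicated how to pass to rational
maps with a single critical point in the Julia set. For the different
situation where the Fatou set is empty, see \cite{A2}.

Here we prove the density theorem for all topological Collet--Eckmann maps
with non-empty Fatou set, with a power rate. In the cases studied in
\cite{A1} and \cite{ABC1} we also determine the power.

Write $J=J(f)$ for the Julia set, $\Crit(f)$ for the critical set, and
$\CC=\Crit(f)\cap J$. In the following definitions the metric is spherical.

\begin{Def}
A rational map $f$ is {\em topological Collet--Eckmann} (TCE) if there are
$\de_0,C>0$ and $\la>1$ such that, for $y\in J$ and $n\geq0$, each component
of $f^{-n}(B(y,\de_0))$ has diameter at most $C\la^{-n}$.
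\end{Def}

\begin{Def}\label{cedef}
Let $f$ be non-hyperbolic and without parabolic cycles. It is
{\em Collet--Eckmann} (CE) if there are $k\geq1$, $C>0$ and $\la>1$ such that
the points $v_c=f^k(c)$, $c\in\CC$, satisfy $|(f^n)'(v_c)|\geq\la^n/C$ for all
$n$. A CE map is {\em slowly recurrent} if
$\dist(f^n(v_c),\CC)\geq e^{-o(n)}$ for $c\in\CC$. The map $f$ is
{\em Misiurewicz} if the $\omega$-limit sets of the points of $\CC$ are
disjoint from $\Crit(f)$.
\end{Def}

Multiple critical points and critical relations are allowed. By Ma\~n\'e's
theorem \cite{Ma}, Misiurewicz maps are slowly recurrent CE maps. Every CE map
is TCE, and so is every semi-hyperbolic map, but a TCE map need not be CE.
The Fatou set of a TCE map consists of attracting basins. See \cite{PR,PRS}
for these facts and for equivalent forms of the TCE condition.

Fix $d\geq2$. The parameter space $\XX$ is either the space $\Rat_d$ of all
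rational maps of degree $d$, or the space of monic centred polynomials of
degree $d$, or the family $z^d+c$. Let $f\in\XX$ be TCE with $J\neq\hat\C$.
In a holomorphic chart centred at $f$, write $|g-f|$ for the distance,
$\B(r)$ for the ball of radius $r$ about $f$, and $\mu$ for Lebesgue measure.
The attracting cycles of $f$ persist for $g$ near $f$. Let $K(g)$ be the set of
points which are attracted to none of them, and put
\[
p(r)=\frac{\mu(\{g\in\B(r):\Crit(g)\cap K(g)\neq\emptyset\})}{\mu(\B(r))}.
\]
A map is counted in $p(r)$ exactly when it is non-hyperbolic or has more
attracting cycles than $f$. Let $q(r)\leq p(r)$ be the proportion of maps in
$\B(r)$ which have more attracting cycles than $f$.

\begin{Main}\label{thmA}
Let $f\in\XX$ be TCE with $J(f)\neq\hat\C$. There is $\alpha>0$ such that
$p(r)\leq r^{\alpha}$ for all small $r$. In particular, hyperbolic maps have
Lebesgue density one at $f$.
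\end{Main}

Let $\ell$ be the largest local degree of an iterate of $f$ at a point of $J$.
Thus $\ell=2$ if the points of $\CC\neq\emptyset$ are simple and none is
mapped to another.

\begin{Main}\label{thmB}
Let $f\in\XX$ and $J(f)\neq\hat\C$. If $f$ is Misiurewicz, there is $C>0$ such
that for all small $r$
\[
C^{-1}r^{2/(\ell-1)}\leq q(r)\leq p(r)\leq C r^{2/(\ell-1)}.
\]
If $f$ is a slowly recurrent CE map, then both $p(r)$ and $q(r)$ are
$r^{2/(\ell-1)+o(1)}$ as $r\to0$.
\end{Main}

Let $\MM_d$ be the connectedness locus of $z^d+c$. For almost every
$c\in\partial\MM_d$ with respect to harmonic measure, the Lyapunov exponent of
the critical value exists and equals $\log d$, see \cite{GS1}. Such a map is
CE and slowly recurrent. So Theorem \ref{thmB} gives the following.

\begin{MainCor}
The area of $\MM_d\cap B(c,r)$ is comparable to $r^{2d/(d-1)}$ as $r\to0$ at
every Misiurewicz parameter $c$. It is $r^{2d/(d-1)+o(1)}$ for harmonically
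almost every $c\in\partial\MM_d$. For the Mandelbrot set the exponent is $4$.
\end{MainCor}

The lower bounds come from maps with a new attracting cycle, and these may
well be hyperbolic. We claim no lower bound for the measure of the
non-hyperbolic maps alone, which is expected to be zero near $f$. We also do
not determine the best $\alpha$ for a general TCE map.

For a TCE map the derivative along a critical orbit need not grow, so Levin's
transversality theorem \cite{L}, used in \cite{ABC1,ABC2}, is not available.
We replace it by two steps. In Section \ref{one}, Gronwall's area formula and
the maximum principle give one nearby map for which a prescribed critical
point is attracted quickly. In Section \ref{most} we show that one such map
forces the same critical point to be attracted for most nearby maps. This step
carries the mean porosity argument of Przytycki and Rohde \cite{PR} over to
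parameter space, with Jensen's formula supplying the bound on the degree.
Theorem \ref{thmB} is proved in Section \ref{sharp} by a covering argument.

\section{Preliminary lemmas}

From now on $f$ is TCE, $J\neq\hat\C$ and $\CC\neq\emptyset$; if
$\CC=\emptyset$ then $f$ is hyperbolic and $p(r)=0$ for small $r$. The theorems
do not depend on the chart. After a conjugation we assume that $\infty$ is an
attracting periodic point, and we use the Euclidean metric near $J$. The letter
$C$ denotes constants which may change from line to line.

Let $U$ be a union of small round discs about the attracting periodic points,
with $f(\overline U)\subset U$ and with $\partial U$ disjoint from the
critical orbits. The disc about $\infty$ is
$U_\infty=\{|z|>R\}\cup\{\infty\}$. For $g$ near $f$ we have
$g(\overline U)\subset U$, and $K(g)$ is the set of points that never enter
$U$. A compact subset of the Fatou set of $f$ misses $K(g)$ when $g$ is close
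enough to $f$. Let $\La\geq2$ be a spherical Lipschitz constant for all $g$
near $f$. Put $\Delta(z)=\min\{1,\dist(z,\CC)\}$. Near $J$ we have
\begin{equation}\label{nonflat}
|f'|\geq\Delta^{d-1}/C,\qquad |f''/f'|\leq C/\Delta .
\end{equation}
We take $\de_0$ small compared with the distance from $J$ to $U$, to the
poles, and to the critical orbits in the Fatou set.

Let $\Ar_n$ be the area of $\C\setminus f^{-n}(U)$. By the TCE condition this
set lies within $C\la^{-n}$ of $J$. The upper box dimension of $J$ is less
than $2$, see \cite{PR,PU}. Hence there is $\beta>0$ with
\begin{equation}\label{area}
\Ar_n\leq Ce^{-\beta n}.
\end{equation}

We need the following estimate of Denker, Przytycki and Urba\'nski
\cite{DPU}, in the form used in \cite{PR}.

\begin{Lem}\label{dpu}
For $x\in J$ and $n\geq1$, the sum $\sum_{j<n}\log(1/\Delta(f^j(x)))$ is at
most $Cn$ once its $\#\CC$ largest terms are omitted.
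\end{Lem}

The next lemma says that shrinking survives a perturbation, down to a power
of the size of the perturbation.

\begin{Lem}\label{stab}
There are $C,\de_1>0$ and $0<\theta<1$ such that the following holds for all
small $\vep\geq0$. Let $X_0,\dots,X_n$ be non-empty connected sets such that
each point of $f(X_j)$ is within spherical distance $\vep$ of $X_{j+1}$.
Suppose that $X_n\subset B(y,\rho)$, where $y\in J$ and $\rho\leq\de_1$. Then
$X_j$ lies in a disc centred on $J$ of radius
\[
C(\min\{\la^{j-n},\rho^\theta\}+\vep^\theta),
\]
and $\diam X_j\leq C(\diam X_n+\vep)^\theta$.
\end{Lem}

\begin{proof}
Let $B$ be a disc of small radius $s$, centred within $\de_0/2$ of $J$. We
first show that the components of $f^{-n}(B)$ have diameter at most
$Cs^{2\theta}$, for some $\theta>0$. Put
$i=\lfloor\log(1/s)/(2\log\La)\rfloor$. The first $i$ images of $B$ have
spherical diameter at most $C\sqrt s$. If the centre stays within $\de_0/2$
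of $J$ up to time $i$, the TCE condition gives the bound $C\la^{-i}$.
Otherwise its first image further away lies in a fixed compact set, disjoint
from $\overline U$ and from the closure of the critical orbits. There all
inverse branches are defined on discs of a fixed size and are bounded by $R$.
Cauchy's estimate gives the bound $C\sqrt s$.

We may assume $\vep>0$. Put $h=\lfloor\log(1/\vep)/(2\log\La)\rfloor$. For
$i\leq h$ the set $f^i(X_j)$ lies within spherical distance $\sqrt\vep$ of
$X_{j+i}$. So both assertions follow, when $n-j\leq h$, from the first
paragraph and the TCE condition. Choose $\de_1$ with
$C\de_1^\theta\leq\de_0/4$. If $n-j>h$, then by downward induction $X_{j+h}$
lies in a disc $B(y',\de_0/2)$ with $y'\in J$. So $X_j$ lies in a component of
$f^{-h}(B(y',\de_0))$. This component meets $J$ and has diameter at most
$C\la^{-h}\leq C\vep^\theta$, if $\theta$ is small.
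\end{proof}

Taking the $X_j$ to be points, we see that $K(g)$ lies within $C|g-f|^\theta$
of $J$. The following fact on mean porous sets is well known, compare
\cite{KR,PR}.

\begin{Lem}\label{porous}
Let $E\subset\D$ be measurable and $\eta>0$. Suppose that for each $t\in E$
there are radii $s_1,\dots,s_m\leq1$ with $s_{i+1}\leq s_i/2$, such that
$B(t,s_i)$ contains a disc of radius $\eta s_i$ disjoint from $E$. Then
$\mu(E)\leq Ce^{-m/C}$, where $C=C(\eta)$.
\end{Lem}

\begin{proof}
For each $t$ and $i$ select the dyadic square containing $t$ whose side is in
$(s_i/2,s_i]$. To each selected square attach the concentric half of one
corresponding disc. The points of the attached disc are at a distance from $E$
comparable to the side of the square, so these discs have bounded overlap.
Hence the selected squares inside any dyadic square $Q$ have total area at
most $C\mu(Q)$. Thus at most half of $Q$ is covered by more than $2C$ of them.
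Iterating this gives the result, since each point of $E$ lies in $m$ selected
squares.
\end{proof}

Finally we mark a critical point, which may split under perturbation. Let
$N=\dim\XX$, and let $m_c\leq d-1$ be the multiplicity of a critical point $c$.
Given $c\in\CC$ and a small $r$, we define a map $g_y\in\XX$ and a critical
point $a(y)$ of $g_y$, holomorphic in $y\in\C^N$ for $|y|<r^{-1/(2d)}$.

If $m_c=1$, or if $\XX$ is the unicritical family, let $g_y$ have coordinates
$ry$, and let $a(y)$ be its critical point near $c$. Otherwise we say that $c$
{\em splits}. In that case the differential of $g\mapsto g'(c)$ at $f$ is not
zero. Rotate the coordinates $(x_1,x')$ so that its kernel is $\{x_1=0\}$. The
equation $g'(c+\zeta)=0$ is then solved by $x_1=\psi(\zeta,x')$, where
$\psi(\zeta,0)$ vanishes to order exactly $m_c$ and
$\partial_{x'}\psi(0,0)=0$. Put
\[
\zeta=C_1r^{1/m_c}y_1,\qquad x'=ry',\qquad a(y)=c+\zeta,
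\]
and let $g_y$ have coordinates $(\psi(\zeta,x'),x')$. For a large constant
$C_1$, these formulas and Cauchy's estimate give the following.
\begin{itemize}
\item[(M1)] Each pair formed by a map in $\B(r)$ and one of its critical
points near $c$ equals $(g_y,a(y))$ for some $y\in\D^N$.
\item[(M2)] We have $g_0=f$, $|g_y-f|\leq Cr(1+|y|)^d$ and
$|a(y)-c|\leq Cr^{1/m_c}|y|$.
\item[(M3)] On $\D^N$ the map $y\mapsto g_y$ is $Cr$-Lipschitz and at most
$m_c$-to-one. Its real Jacobian is $r^{2N}$ if $c$ does not split. If $c$
splits, it is at least $r^{2N}/C(\eta)$ where $|y_1|\geq\eta$, for fixed
$\eta>0$ and small $r$.
\end{itemize}

\section{Attracting one critical point}\label{one}

\begin{Prop}\label{escape}
Let $c\in\CC$. For every large $n$ there is $g\in\XX$ with
$|g-f|\leq C\sqrt{\Ar_n}$ which has a single critical point $c(g)$ near $c$
and satisfies $g^{n+1}(c(g))\in U$.
\end{Prop}

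\begin{proof}
We work in a fixed small ball about $f$ in $\Rat_d$, which has dimension
$2d+1$. We first cut out an analytic set $S\ni f$ along which the dynamics in
the basins is frozen.

For $e\in\Crit(f)$ let $e(g)$ be the zero near $e$ of the $m_e$-th derivative
of $g$, in local coordinates. We impose $m_e-1$ equations to make $e(g)$
critical of multiplicity $m_e$. For a superattracting cycle we impose one
equation for each critical point $e$ on it, saying that $e(g)$ stays on the
cycle. For any other attracting cycle we impose one equation fixing the
multiplier. B\"ottcher and K\oe nigs coordinates now give conformal maps
$\phi_g$ on a neighbourhood of $\overline U$, holomorphic in $g$, with
\[
\phi_f=\mathrm{id},\qquad g\circ\phi_g=\phi_g\circ f .
\]
If $e\in\Crit(f)\setminus J$ first enters $U$ at time $j\geq0$, we require
\begin{equation}\label{frozen}
g^j(e(g))=\phi_g(f^j(e)).
\end{equation}
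For periodic $e$ this has already been imposed. A cycle with non-zero
multiplier attracts a critical point which never lands on it. For one such
point we achieve \eqref{frozen} by the choice of the free constant factor in the
K\oe nigs coordinate. So the basins cost one equation for each point of
$\Crit(f)\setminus J$. Three more equations give
\[
\phi_g(z)=z+\sum_{j\geq1}b_j(g)z^{-j}\qquad\text{on }U_\infty .
\]
Altogether $S$ is defined by $2d+1-\#\CC$ equations. If $f$ is a monic centred
polynomial, then so is each $g\in S$, with the same critical multiplicities.
Hence $S\subset\XX$ in all cases.

By Gronwall's area formula, $\C\setminus\phi_g(U_\infty)$ has area
$\pi R^2-G(g)$, where $G(g)=\pi\sum j|b_j(g)|^2R^{-2j}$. We claim that
\begin{equation}\label{coercive}
|g-f|^2\leq CG(g),\qquad g\in S.
\end{equation}
Indeed, $|\phi_g(z)-z|\leq C\sqrt{G(g)}$ for $|z|\geq2R$. If $P$ is the period
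of $\infty$, then $g^P$ and $f^P$ are therefore $O(\sqrt{G(g)})$-close near
$\infty$ in the spherical metric. The values at $2D+1$ distinct points are
local coordinates on $\Rat_D$, so $g^P$ and $f^P$ are $O(\sqrt{G(g)})$-close
in $\Rat_{d^P}$. Thus a fixed union of repelling cycles of $f$, with more than
$2d$ points, moves by $O(\sqrt{G(g)})$. Since $g$ permutes the moved points
in the same way as $f$ permutes the original ones, \eqref{coercive} follows.

Now let
\[
\Gamma=\{g\in S: g^n(e(g))=f^n(e)\text{ for all }e\in\CC\setminus\{c\}\}.
\]
This analytic set contains $f$. It is cut out by $2d$ equations, so a
non-constant holomorphic disc in $\Gamma$ passes through each of its points.
Put $U_g=\phi_g(U)$. Let $r$ be small, and suppose that
$g^n(c(g))\notin U_g$ for all $g\in\Gamma$ with $|g-f|\leq r$. We show that
$r^2\leq C\Ar_n$. This proves the proposition, because $g(U_g)\subset U$.

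The set $U_g$ is forward invariant, so no point $e(g)$ with $e\in\CC$ enters
it up to time $n$. By \eqref{frozen}, the critical values of $g^n$ in $U_g$
are thus the images under $\phi_g$ of those of $f^n$ in $U$. Consider the
continuous function
\[
\Phi(g)=\mu\bigl(g^{-n}(U_g)\setminus\phi_g(U_\infty)\bigr)
=\int_U\sum_z\Bigl|\frac{\partial z}{\partial w}\Bigr|^2d\mu(w),
\]
where the sum is over the solutions $z\notin\phi_g(U_\infty)$ of
$g^n(z)=\phi_g(w)$. If $w$ is not a critical value of $f^n$, all solutions of
this equation are simple and locally holomorphic in $(g,w)$. The omitted ones
are exactly the points $\phi_g(\zeta)$ with $\zeta\in U_\infty$ and
$f^n(\zeta)=w$, so a solution cannot pass from one kind to the other as $g$
varies. Hence the integrand, and then $\Phi$, is subharmonic on every
holomorphic disc in $\Gamma\cap\{|g-f|<r\}$.

It follows that $\Phi(g)+\vep|g-f|^2$ has no interior maximum, for any
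$\vep>0$. Letting $\vep\to0$, we find $g\in\Gamma$ with $|g-f|=r$ and
\[
\pi R^2-G(g)\geq\Phi(g)\geq\Phi(f)=\pi R^2-\Ar_n .
\]
By \eqref{coercive}, $r^2\leq C\Ar_n$.
\end{proof}

\section{Conclusion and proof of Theorem \ref{thmA}}\label{most}

The next statement holds for any family and any marked point.

\begin{Prop}\label{zeroone}
For every $A\geq1$ there is $\alpha>0$ such that the following holds for
small $\vep>0$. Let $g_t$ and $a(t)$ be holomorphic in $t\in D=B(0,1/\vep)$,
with $|g_t-f|\leq\vep$ and $|a(t)|\leq R$. Suppose that $g_0^n(a(0))\in U$,
where $n=\lceil A\log(1/\vep)\rceil$. Then the set
$E=\{t\in\D:a(t)\in K(g_t)\}$ has area at most $\vep^\alpha$.
\end{Prop}

\begin{proof}
Constants may depend on $f$ and $A$ only. Fix $t_0\in E$, and put
\[
\xi_j(t)=g_t^j(a(t)),\qquad x_j=\xi_j(t_0).
\]
The points $x_j$ are within $C\vep^\theta$ of $J$. Fix small $\de,\kappa>0$
depending only on $f$, and put $h=\lfloor\kappa\log(1/\vep)\rfloor$. For
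$j\leq m$ let $W_{j,m}$ be the component containing $(t_0,x_j)$ of
\[
\{(t,z)\in D\times\hat\C: g_t^{m-j}(z)\in B(x_m,\de)\}.
\]
Lemma \ref{stab}, applied to the projections of these sets, gives
\begin{equation}\label{tube}
W_{j,m}\subset D\times B(x_j,\rho_{m-j}),\qquad
\rho_i=C\min\{\de^\theta,\la^{-\min(i,h)}\}.
\end{equation}
For $\rho\leq\de$ let $\Om_m(\rho)\subset D$ be the component of
$\xi_m^{-1}(B(x_m,\rho))$ containing $t_0$. By connectedness,
$(t,\xi_j(t))\in W_{j,m}$ for $t\in\Om_m(\de)$.

\smallskip\noindent
{\em Step 1. For at least half of the integers $m\in(n,2n]$, the proper map
$(t,z)\mapsto(t,g_t^m(z))$ from $W_{0,m}$ to $D\times B(x_m,\de)$ has degree
at most $C$.}

The map is a composition of proper maps $W_{j,m}\to W_{j+1,m}$ of degree at
most $d$. Suppose that $\Delta(x_j)>C'\la^{-\min(m-j,h)}$, with $C'$ large. By
\eqref{nonflat}, and since $\kappa$ is small, $|g_t'/f'(x_j)-1|<1/2$ on
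$B(x_j,\rho_{m-j})$. So the $j$-th map is injective unless
\begin{equation}\label{exc}
l_j\geq\min(m-j,h),\qquad\text{where }
l_j=\min\{h,\log_\la(C'/\Delta(x_j))\}.
\end{equation}
Any $h$ consecutive points $x_j$ are within
$C\La^h\vep^\theta\leq\la^{-h}$ of an orbit of $f$ in $J$. By Lemma \ref{dpu}
the sum of $l_j$ over such a block is at most $Ch$. Hence
$\sum_{j<2n}l_j\leq Cn$. At most $Cn/h\leq C$ indices have $l_j=h$. Any other
index $j$ satisfies \eqref{exc} for at most $l_j$ values of $m>j$. So the
number of $j<m$ satisfying \eqref{exc} is bounded on average over
$m\in(n,2n]$. This proves Step 1. Call these values of $m$ {\em good}.

\smallskip\noindent
{\em Step 2. There is a constant $\nu$ such that, for good $m$, the function
$\xi_m$ takes no value at more than $\nu$ points of
$\Om_m(\de)\cap B(0,\vep^{-1/2})$.}

Fix $w\in B(x_m,\de)$, and put $F(t)=\prod(a(t)-z)$. The product is over the
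solutions of $g_t^m(z)=w$ with $(t,z)\in W_{0,m}$, counted with multiplicity.
This function is holomorphic on $D$, and $|F|\leq C$ by Step 1. The point
$\xi_m(0)$ lies in $U$, at a definite distance from $w$. So each factor of
$F(0)$ has modulus at least $\La^{-m}/C$, and $|F(0)|\geq\vep^{C}$. By Jensen's
formula, $F$ has a bounded number of zeros in $B(0,\vep^{-1/2})$. Every
$t\in\Om_m(\de)$ with $\xi_m(t)=w$ is a zero of $F$.

\smallskip\noindent
{\em Step 3. For good $m$, the domain $\Om_m(\de/2)$ is simply connected, and
$\xi_m$ maps it properly onto $B(x_m,\de/2)$ with degree at most $\nu$.}

Take a Jordan curve in $\Om_m(\rho)$, where $\rho\leq\de$. By \eqref{tube},
$\xi_j$ maps it into $B(x_j,\rho_{m-j})$, and no $g_t$ has a pole in this
disc. By induction on $j$ and the maximum principle, $\xi_j$ has no pole
inside the curve and maps the inside into the same disc. One more use of the
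maximum principle shows that the inside lies in $\Om_m(\rho)$. So
$\Om_m(\rho)$ is simply connected. As $0\notin\Om_m(\de)$, no circle centred at
$0$ is contained in $\Om_m(\de)$.

Suppose that $\Om_m(\de/2)\not\subset B(0,\vep^{-1/2})$. Then each circle
$|t|=s$ with $1<s<\vep^{-1/2}$ meets $\Om_m(\de/2)$. So it contains an arc in
$\Om_m(\de)$ whose image has length at least $\de/2$. The integral of
$|\xi_m'|^2$ over this arc is at least $\de^2/(8\pi s)$. Integrating in $s$
and using Step 2, we get
\[
\frac{\de^2}{16\pi}\log\frac1\vep\leq\nu\pi\de^2,
\]
which is false for small $\vep$. Thus
$\Om_m(\de/2)\subset B(0,\vep^{-1/2})\Subset D$, and Step 3 follows.

\smallskip\noindent
{\em Step 4. Porosity.}
For good $m$ put $s_m=\dist(t_0,\partial\Om_m(\de/2))\leq1$. Compose
$2(\xi_m-x_m)/\de$ with a Riemann map $(\D,0)\to(\Om_m(\de/2),t_0)$. The
result is a Blaschke product of degree at most $\nu$. On some circle about $0$
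of radius at most $1/10$ its modulus is at least $2\tau$, where
$\tau=\tau(\nu)>0$. By Koebe's theorems,
\begin{equation}\label{half}
\Om_m(\tau\de)\subset B(t_0,s_m/2).
\end{equation}
Since $J$ is nowhere dense, $B(x_m,\tau\de)$ contains a disc of definite size
lying in a fixed compact subset of the Fatou set. This disc misses every
$K(g_t)$. Its centre has a preimage under $\xi_m$ in $\Om_m(\tau\de)$, and
$|\xi_m'|\leq C/s_m$ on $B(t_0,3s_m/4)$. So $B(t_0,s_m)$ contains a disc of
radius $s_m/C$ disjoint from $E$.

Choose a constant $i_0$ such that $\rho_i\leq\tau\de$ for $i\geq i_0$ and small
$\vep$. If $m$ and $m'\geq m+i_0$ are good, then
$\Om_{m'}(\de/2)\subset\Om_m(\tau\de)$ by \eqref{tube}, and
$s_{m'}\leq s_m/2$ by \eqref{half}. So Lemma \ref{porous} applies with at
least $n/(2i_0)$ radii, and $\mu(E)\leq Ce^{-n/C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Fix $c\in\CC$, take the marked family $(g_y,a(y))$, and put
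$\vep=r^{1/(3d)}$. Let $n=\lceil A\log(1/\vep)\rceil$ with $A$ a large
constant. By \eqref{area}, Proposition \ref{escape} and (M1), there is
$y_*\in\D^N$ with $g_{y_*}^n(a(y_*))\in U$. For each unit vector $v$ consider
the line $y=y_*+2\sqrt N\,tv$. By (M2), Proposition \ref{zeroone} applies on
all these lines. In polar coordinates about $y_*$ we obtain
\[
\mu(\{y\in\D^N:a(y)\in K(g_y)\})\leq C\vep^{\alpha}.
\]
By (M1) and (M3), the maps $g\in\B(r)$ for which a critical point near $c$
lies in $K(g)$ have measure at most $Cr^{2N}\vep^\alpha$. The critical points
near $\Crit(f)\setminus J$ are never in $K(g)$. Summing over $c\in\CC$ gives
$p(r)\leq Cr^{\alpha/(3d)}$, which proves the theorem.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sharp}

Now let $f$ be a slowly recurrent CE map, with $k$ and $v_c$ as in Definition
\ref{cedef}. We use the same $\la$ in the CE and TCE conditions. Let $\ell_c$
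be the local degree of $f^k$ at $c\in\CC$, so that $\ell=\max\ell_c$. Put
$L=\log(1/r)$. To treat both parts of the theorem at once, we write
$X\lesssim Y$ for $X\leq CY$ if $f$ is Misiurewicz, and for
$X\leq r^{-o(1)}Y$ otherwise.

We will see that, outside a null set of parameters, a critical orbit which
stays in $K(g)$ must return within about $r^{1/(\ell_c-1)}$ of some $c\in\CC$,
and that the probability of this is at most about the area of the target.

\subsection{Transversality}
For a tangent vector $u=\partial_tg_t|_{t=0}$ to $\XX$ at $f=g_0$, let
\[
T_c(u)=\lim_{n\to\infty}
\frac{\partial_t\,g_t^{k+n}(c)|_{t=0}}{(f^n)'(v_c)} .
\]
The following is a weak form of Levin's theorem \cite{L}. We include a proof
which covers our three parameter spaces and critical relations.

\begin{Lem}\label{trans}
For each $c\in\CC$ there is $u$ with $T_c(u)\neq0$, and with $u'(c)=0$ if
$m_c\geq2$.
\end{Lem}

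\begin{proof}
Let $c_0$ be the last critical point on the orbit of $c$, and put
$c_j=f^j(c_0)$. Then $T_c$ is a non-zero multiple of
$T(u)=\sum_{j\geq0}u(c_j)/(f^j)'(c_1)$. The formula
$\Theta(\chi)=\sum_{j\geq0}\chi(c_{j+1})/(f^j)'(c_1)$ defines a complex measure
on $J$ with a non-zero atom at $c_1$. Choose a smooth function $\chi_0$,
compactly supported in $\C\setminus\overline U$, with $\Theta(\chi_0)\neq0$.
Let $\chi_n$ be the solution vanishing at $\infty$ of
\[
\bar\partial\chi_n=((\bar\partial\chi_0)\circ f^n)\,
\overline{(f^n)'}/(f^n)' .
\]
The right side is uniformly bounded and vanishes on $f^{-n}(U)$. So
$\chi_n\to0$ uniformly, $\chi_n(z)=O(1/z)$, and $\chi_n$ is H\"older with
every exponent less than $1$.

The function $u_n=\chi_n\circ f-f'\chi_{n+1}$ satisfies $\bar\partial u_n=0$
off the poles of $f$. It defines a holomorphic section of $f^*T\hat\C$, that
is, a tangent vector to $\Rat_d$. Also $u_n(z)-u_n(c)=O(|z-c|^{m_c})$. If $f$
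is a polynomial, $u_n$ is a polynomial of degree at most $d-2$, and hence a
constant if $f$ is unicritical. So $u_n$ is tangent to $\XX$. Finally
$T(u_n)=\Theta(\chi_n)-\Theta(\chi_{n+1})$, and these numbers add up to
$\Theta(\chi_0)\neq0$.
\end{proof}

In the marked family $(g_y,a(y))$ for $c$ we may assume that $u$ is the last
coordinate vector. Fixing $y_1,\dots,y_{N-1}\in\D$ and putting $t=ry_N$, we
get a {\em slice} $(g_t,a(t))$, $|t|<r$. Put $v(t)=g_t^k(a(t))$. Uniformly over
slices, as $r\to0$,
\[
\partial_tg_t\to u,\qquad |a'(t)|\leq C,\qquad |v(t)-v_c|\leq Cr .
\]
All these maps lie in a ball $\B=\B(Cr)$.

\subsection{Inverse branches}
Fix $\gamma>0$, small in terms of $\theta,\la,\La$ and $d$. Put
\[
\sigma_c=r^{\gamma/\ell_c^2},\qquad \sigma=\max\sigma_c,\qquad
V_c=B(c,\sigma_c),\qquad V=\bigcup_{c\in\CC}V_c .
\]
Fix a large constant $A$. By slow recurrence there is a small $\rho>0$, with
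$1/\rho\lesssim1$, such that for $c\in\CC$ the disc $B(c,2\rho)$ contains no
point $f^j(e)\neq c$ with $e\in\Crit(f)$ and $0\leq j\leq AL+k$. For
Misiurewicz maps we take $\rho$ independent of $r$.

Call an orbit $z_0,\dots,z_n$ of $g\in\B$ {\em free} if
$\Delta(z_j)\geq r^\gamma$ for $j<n$ and $\dist(z_n,J)\leq\sigma$. By Lemma
\ref{stab} all its points are $o(1)$-close to $J$. Along a free orbit,
\begin{equation}\label{expand}
|(g^i)'(z_j)|\geq r^{3\gamma/\theta}\la^{i/2},\qquad i+j\leq n .
\end{equation}
Indeed, by Lemma \ref{stab} the pullbacks of $B(z_{i+j},r^{2\gamma/\theta})$
along the orbit have diameter at most $Cr^{2\gamma}$. So they miss $\Crit(g)$,
and Schwarz's lemma gives
$|(g^i)'(z_j)|\geq r^{2\gamma/\theta}/(C\la^{-i}+Cr^\theta)$. Applying this to
blocks of length $\lfloor\theta L/\log\la\rfloor$, and to one shorter block,
yields \eqref{expand}.

A {\em branch} of length $n$ over a disc $D$ is a holomorphic function
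$H:\B\times D\to\C$ with $g^n(H(g,\zeta))=\zeta$, such that all these orbits
of length $n$ are free. It is determined by $H(f,\cdot)$. Put
$w(H)=\sup|\partial_\zeta H|$. By Lemma \ref{stab}, the orbits of $H(g,\zeta)$
and $H(f,\zeta)$ stay within $Cr^\theta$ of each other. So \eqref{nonflat}
gives
\begin{equation}\label{compare}
\exp(-nr^{\theta/2})\leq
\Bigl|\frac{\partial_\zeta H(g,\zeta)}{\partial_\zeta H(f,\zeta)}\Bigr|
\leq\exp(nr^{\theta/2}).
\end{equation}
An {\em entry branch} is a branch over some $V_c$ for which $H(f,\cdot)$
extends to an inverse branch of $f^n$ on $B(c,2\rho)$.

\begin{Lem}\label{entry}
If an orbit $z_0,z_1,\dots$ of $g\in\B$ first enters $V$ at time $n$, then
$z_0=H(g,z_n)$ for an entry branch $H$ of length $n$.
\end{Lem}

\begin{proof}
Let $z_n\in V_c$. The component through $(g,z_0)$ of the set
$\{(\tilde g,z)\in\B\times\hat\C:\tilde g^n(z)=z_n\}$ projects onto $\B$, so
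it contains a point $(f,z')$. By Lemma \ref{stab},
$|f^j(z')-z_j|\leq Cr^\theta$. Hence $|f^j(z')-e|\geq\sigma_e/2$ for $j<n$ and
$e\in\CC$.

Pull $B(c,2\rho)$ back along the orbit of $z'$. Suppose that the pullback at a
time $j<n$ contains a critical point $e$, necessarily in $\CC$. If $n-j>AL$,
the pullback has diameter less than $r$, which is impossible. Otherwise
$f^{n-j}(e)=c$, so $n-j<k$ and $\ell_e\geq2\ell_c$. Since $c$ is the only
critical value of $f^{n-j}$ in $B(c,2\rho)$, the preimage of $V_c$ in the
pullback is connected. Thus
$|f^j(z')-e|\leq C\sigma_c^{\ell_c/\ell_e}\leq C\sigma_e^2$, which is again
impossible.

So the pullbacks are the images of univalent maps $\varphi_j$ on
$B(c,2\rho)$ which omit $\CC$. By Koebe's theorem, $\Delta\circ\varphi_j$
varies by a factor $1+o(1)$ on $V_c$, so it is at least $r^{\gamma/4}/3$
there. For $\zeta\in V_c$, Lemma \ref{stab} now shows that the component of
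$\{\tilde g^n(z)=\zeta\}$ through $(f,\varphi_0(\zeta))$ gives only free
orbits. It is an unbranched covering of $\B$, hence a graph. These graphs
define $H$.
\end{proof}

\begin{Lem}\label{speed}
Let $H$ be a branch of length $n$, and suppose that $|H(g,\zeta)-v_c|\leq s$
for some $g$, $\zeta$ and $s\geq r$. Then
$|\partial_gH(\cdot,\zeta)|\leq Cs/r$ on $\B$. If moreover $s=O(r)$, and $H$
is an entry branch or $n>L$, then on each slice for $c$ we have, uniformly,
\begin{equation}\label{cross}
\partial_t\bigl(v(t)-H(g_t,\zeta)\bigr)=T_c(u)+o(1).
\end{equation}
\end{Lem}

\begin{proof}
Along any holomorphic family, with $z_j=g_t^j(H(g_t,\zeta))$, we have
\[
\partial_tH(g_t,\zeta)
=-\sum_{j<n}\frac{(\partial_tg_t)(z_j)}{(g_t^{j+1})'(z_0)} .
\]
By \eqref{expand}, $|\partial_gH|\leq r^{-1/4}$. This settles the case
$s\geq r^{3/4}$. Otherwise it shows that
$H(\B,\zeta)\subset B(v_c,r^{1/2})$. Then $|z_j-f^j(v_c)|\leq Cr^{1/4}$ for
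$j\leq j_0=\lfloor L/(4\log\La)\rfloor$. By slow recurrence, $n>j_0$ if $H$ is
an entry branch. By slow recurrence and \eqref{nonflat},
$(g_t^j)'(z_0)/(f^j)'(v_c)\to1$ uniformly for $j\leq j_0$. By \eqref{expand},
the terms with $j\geq j_0$ contribute
$O(\la^{-j_0}r^{-3\gamma/\theta})=o(1)$. So the sum is bounded. On a slice,
and if $n>j_0$, it tends to $\sum_{j\geq0}u(f^j(v_c))/(f^{j+1})'(v_c)$.
Finally $v'(t)=(\partial_tg_t^k)(a(t))$, since $a(t)$ is critical. Adding the
two limits gives $T_c(u)$.
\end{proof}

\begin{Lem}\label{sum}
For $s\geq r$, the entry branches whose image meets $B(v_c,s)$ satisfy
$\sum w(H)^2\lesssim s^2$.
\end{Lem}

\begin{proof}
Consider the branches over one disc $V_e$, and write $\varphi=H(f,\cdot)$. By
\eqref{compare} and Koebe's theorem,
\[
w(H)^2\leq C\rho^{-2}\exp(2nr^{\theta/2})\,\mu(\varphi(B(e,\rho))).
\]
For a given length $n$, the sets $\varphi(B(e,\rho))$ are disjoint and miss
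$f^{-n}(U)$. By \eqref{area}, the lengths $n>AL$ contribute at most $r^2$ if
$A$ is large.

If $n\leq AL$, then $\varphi$ omits $v_c$ on $B(e,2\rho)$. By Lemma
\ref{speed}, $\varphi(V_e)$ meets $B(v_c,Cs)$. So
$\varphi(B(e,\rho))\subset B(v_c,Cs)$ by Koebe's theorem, with a larger $C$.
These lengths contribute at most $CLs^2/\rho^2$, which suffices in the slowly
recurrent case. If $f$ is Misiurewicz, fix a disc $B'\subset B(e,\rho)$ in the
Fatou set which is disjoint from all its forward images. The sets
$\varphi(B')$ are then disjoint also for different lengths, and
$w(H)^2\leq C\mu(\varphi(B'))$. This gives the bound $Cs^2$.
\end{proof}

For orbits which never enter $V$, cover all the sets $K(g)$, $g\in\B$, by
finitely many discs $D$ of radius $r^{\theta/2}$ centred on $J$. Let
$z_0,z_1,\dots$ be an orbit in $K(g)\setminus V$, with $z_n\in D$. Apply Lemma
\ref{stab} to the component of $\{\tilde g^n(z)\in2D\}$ through $(g,z_0)$. All
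its orbits are within $Cr^{\theta^2/2}$ of the given one, so it is the graph
of a branch over $2D$. We call the restriction to $D$ a {\em terminal branch}.
As in the last proof, for fixed $r$ the terminal branches of length $n$
satisfy
\begin{equation}\label{terminal}
\sum w(H)^2\leq C(r)\exp(2nr^{\theta/2})\Ar_n\to0\qquad(n\to\infty).
\end{equation}

\subsection{The upper bound}
Let $M\lesssim1$ be large, to be chosen below, and put
\[
Z=\bigcup_{e\in\CC}B\bigl(e,(Mr)^{1/(\ell_e-1)}\bigr).
\]
Cover each $V_e\setminus Z$ by discs $Q=B(x,\eta\rho_Q)$, where
$x\in V_e\setminus Z$ and $\rho_Q=|x-e|$. Here $\eta$ is a small constant, and
we use a bounded number of discs for each dyadic range of $\rho_Q$. Put
$D_Q=\rho_Q^{\ell_e-1}$ and $s_Q=C(\rho_Q^{\ell_e}+r)$. Since
$(g^k)'=(f^k)'+O(r)$ near $e$, we have, for $g\in\B$ and $z,z'\in Q$,
\begin{equation}\label{fold}
|g^k(z)-g^k(z')|\geq D_Q|z-z'|/C,\qquad g^k(Q)\subset B(v_e,s_Q).
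\end{equation}
Summing two geometric series gives
\begin{equation}\label{geom}
\sum_Q(s_Q/D_Q)^2\leq C(\sigma^2+M^{-2}).
\end{equation}

Fix a slice for $c\in\CC$. From now on let $z_1=z_1(t)$ be the first point in
$V$ on the orbit of $v(t)$, and let $z_{i+1}$ be the first point in $V$ on the
orbit of $g_t^k(z_i)$. Suppose that $z_1,\dots,z_m$ exist and that
$z_1,\dots,z_{m-1}\notin Z$. By Lemma \ref{entry}, $t$ then has an
{\em itinerary} $(H_0,Q_1,H_1,\dots,Q_{m-1},H_{m-1})$, where the $H_i$ are
entry branches and
\[
v(t)=H_0(g_t,z_1),\qquad z_i\in Q_i,\qquad g_t^k(z_i)=H_i(g_t,z_{i+1}).
\]
Let $t$ and $t'$ share an itinerary, and put $d_i=|z_i(t)-z_i(t')|$. By
\eqref{cross} with $\zeta=z_1(t')$, we have $|t-t'|\leq Cw(H_0)d_1$. By
\eqref{fold} and Lemma \ref{speed},
\[
D_{Q_i}d_i/C\leq w(H_i)d_{i+1}+C(s_{Q_i}/r)|t-t'|.
\]
With $\omega(Q,H)=2Cw(H)/D_Q$, it follows that
\begin{equation}\label{rec}
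d_i\leq\tfrac12\omega(Q_i,H_i)\,d_{i+1}
+C\frac{s_{Q_i}}{D_{Q_i}}\frac{w(H_0)}{r}\,d_1 .
\end{equation}
Sum over the branches $H_0$, and over the pairs $(Q,H)$, that can occur. Lemma
\ref{sum} gives
\[
\sum w(H_0)^2\lesssim r^2,\qquad
\sum\omega(Q,H)^2\lesssim\sum_Q(s_Q/D_Q)^2,
\]
with implied factors independent of $M$. By \eqref{geom} we can choose
$M\lesssim1$ so that $\sum\omega(Q,H)^2\leq1/2$, and so that the coefficient
of $d_1$ in the last term of \eqref{rec} is at most $1/2$. Then $d_i\geq d_1$
implies $d_i\leq\omega(Q_i,H_i)d_{i+1}\leq d_{i+1}$. By induction,
\begin{equation}\label{cyl}
|t-t'|\leq Cw(H_0)\prod_{i=1}^{m-1}\omega(Q_i,H_i)\cdot d_m .
\end{equation}

We bound the area of a set by $\pi$ times its squared diameter, and sum
over itineraries. The parameters with $a(t)\in K(g_t)$ are of three kinds.
\begin{itemize}
\item Some $z_m$ lies in $Z$. Take the first such $m$. For two such parameters
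with the same itinerary, $d_m\leq2(Mr)^{1/(\ell-1)}$. So the total area is
\[
\lesssim r^2\sum_{m\geq1}2^{-m}(Mr)^{2/(\ell-1)}\lesssim r^{2+2/(\ell-1)}.
\]
\item All $z_m$ exist and none lies in $Z$. The area is $\lesssim2^{-m}r^2$
for every $m$, so it is zero.
\item Only $z_1,\dots,z_{m-1}$ exist, for some $m\geq1$, and none lies in $Z$.
End the itinerary with a terminal branch $H_{m-1}$ of large length $n$, and
let $z_m$ be the corresponding endpoint. The proof of \eqref{cyl} still
applies. Letting $n\to\infty$ in \eqref{terminal}, we see that the area is
zero.
\end{itemize}
Fubini's theorem, (M1) and (M3) now give $p(r)\lesssim r^{2/(\ell-1)}$.

\subsection{The lower bound}
We use the mechanism which produces small copies of the Mandelbrot set near
preperiodic parameters \cite{EE,Mc}. Choose $c$ with $\ell_c=\ell$. By
maximality, no critical point is mapped to $c$ by a positive iterate.

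Let $\eta>0$ be a small constant, and let $j$ be the first time with
$|(f^j)'(v_c)|\geq1/(\eta r)$. Then $j=O(L)$. By slow recurrence and Lemma
\ref{stab}, there is a small $\rho'\gtrsim1$ such that $B(f^j(v_c),2\rho')$
and its pullbacks along the orbit of $v_c$ miss $V$. In particular the
pullbacks are univalent. Every disc of radius $\de_0$ centred on $J$ contains
a preimage of $c$ of bounded order. So by the TCE condition,
$B(f^j(v_c),\rho')$ contains a point $x'$ with $f^i(x')=c$ and
$i\leq C\log(1/\rho')$. The orbit of $x'$ misses $V$ before time $i$.
Otherwise some $f^{i'}(e)$, with $e\in\CC$ and $1\leq i'\leq i$, would be
within $C\La^i\sigma<\rho$ of $c$, and hence equal to $c$.

Pulling $x'$ back gives a point $x$ with $|x-v_c|\leq C\eta r$. Its orbit
first enters $V$ at the point $c$, at time $n=i+j=O(L)$, and
$|(f^n)'(x)|\lesssim1/r$. Let $H$ be its entry branch. By \eqref{compare},
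Koebe's theorem and Lemma \ref{sum}, we have
$r\lesssim|\partial_\zeta H|\lesssim r$ on $\B\times V_c$.

Take a slice for $c$ with $\eta/2\leq|y_l|\leq\eta$ for all $l<N$, and put
$F(t)=v(t)-H(g_t,a(t))$. By Lemma \ref{speed}, (M2) and (M3), we have
$F'=T_c(u)+o(1)$ and $|F(0)|\leq C\eta r$ for small $r$, with $C$ independent
of $\eta$. So $F$ has a zero $t_*$ with $|t_*|<r/2$, if $\eta$ is small.

For a new large $M\lesssim1$ put $b=r^{1/(\ell-1)}/M$. Let $|t-t_*|<rb/M$ and
$B=B(a(t),b)$. As $m_c\leq\ell-1$, the disc $B$ lies in
$B(c,Cr^{1/(\ell-1)})\subset V_c$. There
$|(g_t^k)''|\leq Cr^{(\ell-2)/(\ell-1)}$. Since $a(t)$ is critical, it follows
that $|g_t^k(z)-v(t)|\leq Crb/M$ on $B$. Hence
\[
g_t^k(B)\subset B\bigl(H(g_t,a(t)),Crb/M\bigr)\subset H(g_t,\tfrac12B),
\]
where the last inclusion holds for a suitable $M\lesssim1$ by Koebe's
one-quarter theorem. Thus $g_t^{k+n}(B)\subset\frac12B$, and $g_t$ has an
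attracting periodic point in $B$. Its cycle is new, because $B$ is close to
$J$.

These parameters fill a proportion $(b/M)^2\gtrsim r^{2/(\ell-1)}$ of the
slice. By Fubini's theorem and (M3), $q(Cr)\gtrsim r^{2/(\ell-1)}$. This
completes the proof of Theorem \ref{thmB}. \qed

\end{document}
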